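\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{introtheorem}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
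\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\init}{in}

\begin{document}
\title{Trianguline Hilbert Eigenforms Have Finite Slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\neq\QQ$ be a totally real field and $p$ any prime. We show that a $p$-adic Hilbert eigensystem, with irreducible Galois representation and integral Sen weights, comes from an overconvergent form of finite slope as soon as it is trianguline above $p$, two degenerate local types being set aside. Nothing is assumed about the residual representation or the splitting of $p$. The proof raises and lowers the level along one-parameter families.
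\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kisin \cite{Ki} showed that the Galois representation of an overconvergent eigenform of finite slope has a crystalline period, and he conjectured that this property characterizes the points of the eigencurve. In the language of Colmez \cite{Co}, finite slope should be equivalent to being \emph{trianguline} at $p$. Emerton \cite{Em11} proved this overconvergent Fontaine--Mazur conjecture under hypotheses on the residual representation. His proof rests on the $p$-adic Langlands correspondence for $\GL_2(\QQ_p)$.

Now let $F$ be totally real of degree $g\geq2$. Between classical Hilbert eigenforms of finite slope and overconvergent ones lie the $I$-classical forms of Breuil \cite{Br}, indexed by the sets $I$ of embeddings of $F$. Hsu \cite{Hsu} proved a slope criterion for $I$-classicality and asked, following Kisin, whether these classes of forms can be recognized from their Galois representations. For the smallest class, that of classical forms, there is the following recent theorem.

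\begin{introtheorem}[Jiang {\cite[Theorem 1.1]{Ji2}}, extending \cite{Ji1}]\label{thm:jiang}
Let $\rho$ be a two-dimensional $p$-adic representation of $\Gal_F$ whose Hecke eigensystem has a nonzero eigenvector in the completed cohomology $\tilde H^g$ of the Hilbert modular variety. If $\rho$ is absolutely irreducible and de Rham with regular Hodge--Tate weights, then it is attached to a classical Hilbert eigenform.
\end{introtheorem}

This paper treats the largest class, $I=\varnothing$, which is the subject of Kisin's conjecture. Overconvergent Hilbert eigenforms of finite slope are known to be trianguline \cite{KPX,Liu}. The converse is a case of \cite[Conjecture 1.2.3]{Han}. We prove it for \emph{pro-modular} representations, meaning points of the big Hecke algebra (Definition~\ref{def:promod}), in the following form. Here $\eps$ is the cyclotomic character and $\rho_\fp=\rho|_{\Gal_{F_\fp}}$.

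\begin{introtheorem}[Theorem~\ref{thm:main} and Lemma~\ref{lem:choose}]\label{thm:intro}
Let $p$ be any prime and let $\rho\colon\Gal_F\to\GL_2(\overline\QQ_p)$ be irreducible and pro-modular of tame level $\fn$. Assume that
\begin{enumerate}
\item $\det\rho$ is de Rham and the Sen weights of $\rho$ lie in $\ZZ_p$;
\item for every $\fp\mid p$, the representation $\rho_\fp$ is trianguline, and is neither scalar nor a twist of a non-split extension $\left(\begin{smallmatrix}1&*\\0&\eps\end{smallmatrix}\right)$.
\end{enumerate}
Then $\rho$ is a $p$-adic limit of representations attached to classical cuspidal eigenforms of tame level $\fn$ and of constant finite slope. In particular, $\rho$ is attached to an overconvergent Hilbert eigenform of finite slope. If every $\rho_\fp$ is reducible, these forms can be taken nearly ordinary.
\end{introtheorem}

\begin{remark}
Condition (1) holds whenever the Sen weights are integers, as they are for the forms in \cite{Br,Hsu}. The reduction of $\rho$ may be reducible, and $p$ may equal $2$ or ramify in $F$. Finite slope is meant as on eigenvarieties, so a nebentypus at $p$ is allowed on the whole diagonal torus.
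\end{remark}

Here is the idea of the proof. With the determinant fixed, the trianguline locus in the big Hecke algebra has dimension at least $g$, the dimension of weight space. If $\rho$ is isolated in its fiber over weight space, then de Rham points accumulate at $\rho$, and Theorem~\ref{thm:jiang} makes them classical. So the task is to rule out a disc of trianguline points of constant weight. On such a disc we find a point that satisfies the level raising condition at an auxiliary prime $\fq$ \emph{exactly}, and whose Selmer group shrinks when $\fq$ is added to the level. By induction this point has finite slope at the higher level. We then remove $\fq$ again, using Shimura curves. This gives infinitely many eigenforms of fixed level, fixed weight and bounded slope, which is impossible. The argument needs eigenvectors at all points of the Hecke algebra, and we first prove that they exist (Theorem~\ref{thm:eigen}).

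We now describe the closest earlier work and the ideas taken from it. Under Taylor--Wiles hypotheses, Breuil--Hellmann--Schraen \cite{BHS} use patching to relate the trianguline conjecture to crystalline automorphy lifting. We do not patch, which is why no residual hypothesis is needed. Our auxiliary primes are a characteristic zero version of those of Ramakrishna \cite{Ram}, which Khare \cite{Kh} applied to modularity. The change of level follows Mazur and Ribet \cite{Ri}, as extended in \cite{Ja,Raj}, and it alternates between definite and indefinite algebras as in \cite{BD}. Newton \cite{Ne1,Ne2} brought these arguments to completed cohomology. The proof of Theorem~\ref{thm:eigen} is Sorgdrager's computation with symbols of Casimir operators \cite{So}, carried out for the families of infinitesimal characters of \cite{DPS}. Finiteness over a ramified torus is due, for a single Banach representation, to Zhao--Hu \cite{ZH}. The passage from such bounds to the nonvanishing of eigenspaces goes back to \cite{GN,BHHMS}.

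Theorem~\ref{thm:intro} is not the whole conjecture. We assume pro-modularity, and we exclude two local types. We also do not reach Sen weights outside $\ZZ_p$, since no classical point is $p$-adically close to them. Does every component of the trianguline locus contain a point with weights in $\ZZ_p$? The intermediate sets $I$ are not treated here either.

Section~\ref{sec:setup} sets up Hecke algebras and trianguline points. Section~\ref{sec:eigen} produces eigenvectors, and Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:intro}.

\subsection*{Notations}
Let $L/\QQ_p$ be a finite extension, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. We enlarge $L$ freely, so that the points under discussion are $L$-rational. Let $\Sigma=\coprod_{\fp\mid p}\Sigma_\fp$ be the set of embeddings $F\to L$, and put $d_\fp=\#\Sigma_\fp$ and $F_p=F\otimes\QQ_p$. Let $\varpi_\fp$ be a uniformizer of $F_\fp$, and normalize $\val_p(p)=1$. Uniformizers correspond to geometric Frobenius elements, and $\eps$ has weight $1$. We write $h^i=\dim H^i$, and $\ad$ for the trace zero adjoint representation. ``Almost all'' means all but finitely many.

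\section{$p$-adic Hilbert eigenforms}\label{sec:setup}

\subsection{Hecke algebras}\label{sec:hecke}
Fix an ideal $\fn$ prime to $p$ and a totally odd de Rham character $\psi\colon\Gal_F\to\cO^\times$. The letter $Q$ always denotes a finite set of primes not dividing $\fn p$. Let $G_Q$ be the Galois group of the maximal extension of $F$ unramified outside $\fn pQ\infty$.

Let $\cA_Q$ be the set of regular algebraic cuspidal representations $\pi$ of $\GL_2(\mathbb A_F)$ such that
\begin{itemize}
\item the associated Galois representation $\rho_\pi$ has determinant $\psi$,
\item the conductor of $\pi$ away from $pQ$ divides $\fn$, and
\item $\pi_\fq$ is an unramified twist of the Steinberg representation for all $\fq\in Q$.
\end{itemize}
We use local--global compatibility for $\rho_\pi$ at all finite places; see \cite{Sk} and its references.

Let $\TT_Q$ be the closed $\cO$-subalgebra of $\prod_{\pi\in\cA_Q}\overline\ZZ_p$ generated by the Hecke operators $T_\fl,S_\fl$ for $\fl\nmid\fn pQ$. It is reduced, $\cO$-flat, and a finite product of complete Noetherian local rings. By the Chebotarev theorem, it does not change if finitely many $\fl$ are omitted. Let $\cX_Q$ be its rigid generic fiber. Each $y\in\cX_Q$ has a semisimple representation $\rho_y$ of $G_Q$.

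\begin{definition}\label{def:promod}
A representation with determinant $\psi$ is \emph{pro-modular of tame level $\fn$} if it is isomorphic to $\rho_y$ for some $y\in\cX_\varnothing$.
\end{definition}

Suppose that $\rho_y$ is absolutely irreducible. Two properties pass to $y$ from the Zariski dense set $\cA_Q$.
\begin{enumerate}
\item[(L1)] The conductor of $\rho_y$ away from $pQ$ divides $\fn$. Indeed, Swan conductors are locally constant, and inertia invariants can only grow under specialization.
\item[(L2)] For $\fq\in Q$, the semisimplification of $\rho_y|_{\Gal_{F_\fq}}$ is $\chi\oplus\chi\eps$, where $\chi$ is one of the two unramified characters with $\chi^2\eps=\psi$.
\end{enumerate}

\subsection{Completed cohomology}\label{sec:cc}
Fix a real place of $F$. Let $B_Q$ be the quaternion algebra that is ramified at all the other real places and whose set of ramified finite places is $Q$. Its Shimura variety is a finite set or a compact curve, according as $g+\#Q$ is even or odd. We give it tame level $K_1(\fn)$, with maximal level at $Q$. We also use the Hilbert modular variety of tame level $K_1(\fn)$.

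For a variety of either kind, of dimension $i$, consider the completed cohomology $\tilde H^i$ with coefficients in $L$ \cite{Em06}. Take the subspace on which the center acts by the character corresponding to $\psi$. We call it $\Pi_Q$ in the first case and $\Pi^{\mathrm{Hilb}}$ in the second. These are admissible Banach representations of $\GL_2(F_p)$. We write $[y]$ for the eigenspace of almost all $T_\fl,S_\fl$ with the eigenvalues given by $\rho_y$.

We recall their duals \cite{CE}. Let $H\subset\SL_2(F_p)$ be a small uniform open subgroup, and put $\Lambda=\cO[[H]]$. Let $X$ be the variety of level $Z_1H$ at $p$, where $Z_1$ is central, open, and has torsion-free quotient $Z_0$ modulo the closure of the global units in the level. The tower above $X$ has group $Z_0\times H$. Its monodromy lies in $H$, since elements of arithmetic groups have global units as reduced norms. Let $Z_0$ act on all coefficient systems through the fixed central character. Then the dual of our Banach space is the direct summand of $H_i(X,\Lambda)[1/p]$ cut out by that character. We pass to this summand in all (co)homology groups without further mention.

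\subsection{Trianguline points}
Let $\cR$ be the Robba ring of $F_\fp$ with coefficients in $L$, and let $\cR(\delta)$ be the rank one $(\varphi,\Gamma)$-module of a character $\delta$ of $F_\fp^\times$. A two-dimensional representation is \emph{trianguline} if its $(\varphi,\Gamma)$-module $D$ contains some $\cR(\delta)$. We use the following facts from \cite[\S4.4 and \S6.2]{KPX}.
\begin{itemize}
\item In a family over an affinoid, cohomology is computed by a perfect complex in degrees $[0,2]$, compatible with base change. The Euler characteristic is $-d_\fp$ times the rank.
\item We have $h^0(\cR(\delta))=1$ if $\delta=\prod\tau^{-n_\tau}$, and $h^2(\cR(\delta))=1$ if $\delta=\eps\prod\tau^{n_\tau}$, with integers $n_\tau\geq0$. In all other cases these groups vanish.
\item The saturation of a submodule $\cR(\delta)\subset D$ has parameter $\delta\prod\tau^{-n_\tau}$ with $n_\tau\geq0$. Here $n_\tau=0$ exactly when $\cR(\delta)$ has nonzero image in the $\tau$-part of the Sen module of $D$.
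\end{itemize}
It follows that a given $D$ contains $\cR(\delta)$ for only countably many $\delta$, and that the \emph{slopes} $\val_p\delta(\varpi_\fp)$ of these $\delta$ form a discrete set. By Kedlaya's slope theory the slopes are nonnegative, and they are positive if the representation is irreducible.

Let $\cT$ and $\cW$ be the rigid spaces of continuous characters of $F_p^\times$ and of $(\cO_F\otimes\ZZ_p)^\times$. Their dimensions are $\sum_\fp(d_\fp+1)$ and $g$. For $z=(y,\delta)\in\cX_Q\times\cT$, the image of $\delta$ in $\cW$ is called the \emph{weight} of $z$, and we put
\[
E_\fp=D_{\mathrm{rig}}(\rho_{y,\fp})(\delta_\fp^{-1}),\qquad \eta_\fp=\delta_\fp^2\psi_\fp^{-1}.
\]

\begin{definition}
Let $\cZ_Q$ be the set of $z=(y,\delta)$ such that $\rho_y$ is absolutely irreducible and, for all $\fp\mid p$, we have $h^0(E_\fp)=1$ and $h^2(E_\fp)=0$, and a basis $s_\fp$ of $H^0(E_\fp)$ spans a saturated submodule.
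\end{definition}

At such a point there is an exact sequence $0\to\cR s_\fp\to E_\fp\to\cR(\eta_\fp^{-1})\to0$.

\begin{lemma}\label{lem:choose}
If $\rho_y$ is absolutely irreducible and satisfies condition \textup{(2)} of Theorem~\ref{thm:intro}, then $(y,\delta)\in\cZ_Q$ for some $\delta$. When $\rho_{y,\fp}$ is reducible, we can take $\delta_\fp$ of slope $0$.
\end{lemma}
\begin{proof}
Suppose first that $\rho_{y,\fp}$ contains a character $\chi$, and take $\delta_\fp=\chi$. Then $h^0(E_\fp)=1$, because $\rho_{y,\fp}$ is not scalar. Also $h^2(E_\fp)=0$ unless the quotient character is $\chi\eps$. In that case the extension splits by hypothesis, and we take $\delta_\fp=\chi\eps$ instead.

If $\rho_{y,\fp}$ is irreducible, choose a submodule $\cR(\delta_\fp)$ of minimal slope. Then every nonzero element of $H^0(E_\fp)$ spans a saturated submodule. As $\eta_\fp^{-1}$ has negative slope, $h^2(E_\fp)=0$. Suppose that $s,s'\in H^0(E_\fp)$ are independent. Their images in the $\tau$-part of the Sen module are $\Gamma$-invariant and independent over $L$, so they form a basis of it. This holds for all $\tau$, so $s\wedge s'$ generates $\det E_\fp$. Then $E_\fp$ is trivial, which contradicts irreducibility.
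\end{proof}

\begin{lemma}\label{lem:local}
In a neighborhood of any of its points $z$, the set $\cZ_Q$ is a Zariski closed subspace $\cZ$ of an affinoid open of $\cX_Q\times\cT$. The representations $\rho_y$ and the sections $s_\fp$ form families over $\cZ$, and $\dim_z\cZ\geq\dim_y\cX_Q-g$.
\end{lemma}
\begin{proof}
Near an absolutely irreducible point, the pseudo-representation comes from a family of absolutely irreducible representations. After shrinking, the cohomology of $E_\fp$ is computed by a complex of free modules of ranks $h^0=1$, $h^1=2d_\fp+1$ and $h^2=0$. Let $\cZ$ be the locus where the differentials of these complexes vanish. A basis in degree $0$ gives the section $s_\fp$ over $\cZ$. Its images in the Sen modules stay nonzero near $z$, so it stays saturated. Finally,
\[
\dim_z\cZ\geq\dim_y\cX_Q+\sum_\fp(d_\fp+1)-\sum_\fp(2d_\fp+1)=\dim_y\cX_Q-g.\qedhere
\]
\end{proof}

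\subsection{Eigenvarieties}\label{sec:ev}
Call $(y,\delta)\in\cZ_Q$ \emph{classical} if $y$ comes from some $\pi\in\cA_Q$ that is a principal series at every $\fp\mid p$, and all the weights of the $\eta_\fp$ are positive. Then $\delta$ singles out a $p$-stabilization of $\pi$, with normalized $U_\fp$-eigenvalues $\delta_\fp(\varpi_\fp)$.

We identify $\cT$ in the usual way (cf.\ \cite[\S3]{BHS}) with the space of characters of the diagonal torus of $\GL_2(F_p)$ having the fixed central character. Let $\cE_Q\subset\cX_Q\times\cT$ be the set of $(y,\delta)$ such that Emerton's Jacquet module $J_B(\Pi_Q[y]^{\mathrm{la}})$ has a nonzero eigenvector for $\delta$. By \cite[\S2.3, in particular Proposition 2.3.3]{Em06}, it is the set of points of a rigid space that is finite over $\cT$ and has discrete fibers over $\cW$. We need only the following properties.
\begin{enumerate}
\item[(E1)] $\cE_Q$ contains the classical points and all their limits.
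\item[(E2)] $\cE_Q$ has only finitely many points of a given weight and of bounded slopes.
\end{enumerate}

\section{Existence of eigenvectors}\label{sec:eigen}

Completed homology is not finite over the Hecke algebra, so the following statement is not formal.

\begin{theorem}\label{thm:eigen}
The space $\cX_Q$ is equidimensional of dimension $2g$, and $\Pi_Q[y]\neq0$ for every $y\in\cX_Q$. Moreover, $\Pi^{\mathrm{Hilb}}[y]\neq0$ for every $y\in\cX_\varnothing$.
\end{theorem}

Let $X$ and $i$ be as in Section~\ref{sec:cc}. Write $\TT$ for $\TT_Q$ in the quaternionic case and for $\TT_\varnothing$ in the Hilbert case. Each class in $H^i_c(X,\Lambda)$ gives a map $H_i(X,\Lambda)\to\Lambda$. Let $M$ be the quotient of $H_i(X,\Lambda)$ by the common kernel of these maps. It embeds in a finite free $\Lambda$-module.

In the quaternionic case, $M$ is all of $H_i(X,\Lambda)$. Indeed, $X$ is compact, so the common kernel is the $\Lambda$-torsion submodule. For $i=0$ the module is free. For $i=1$, Poincar\'e duality identifies it with $H^1(X,\Lambda)$. This maps to the torsion-free module $\Hom_\Lambda(H_1,\Lambda)$ with kernel $\operatorname{Ext}^1_\Lambda(H_0,\Lambda)$. The kernel vanishes, since $H_0$ is finite over $\cO$ and $\dim H\geq 3$.

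\subsection{Casimir operators}
Let $D(H)$ be the algebra of locally analytic distributions on $H$. For $\tau\in\Sigma$, let $\Delta_\tau\in D(H)$ be the Casimir element of the $\tau$-factor of $\mathfrak{sl}_2(F_p)\otimes_{\QQ_p}L$, normalized to act on $\operatorname{Sym}^{n-2}$ by $(n-1)^2$. Let $c_\tau(y)$ be the square of the difference of the two $\tau$-Sen weights of $\rho_y$. This is an analytic function on the generic fiber of $\TT$ \cite{DPS,PQ}.

\begin{lemma}\label{lem:casimir}
The Hecke action on $M$ extends to a faithful continuous action of $\TT$, and $\Delta_\tau=c_\tau$ on $D(H)\otimes_\Lambda M$.
\end{lemma}
\begin{proof}
Let $V$ run through the nontrivial representations $\bigotimes_\tau\operatorname{Sym}^{k_\tau-2}$ in which the $k_\tau$ have the parity imposed by $\psi$. Then $D(H)$ injects into $\prod_V\End(V)$, because polynomials are dense in the locally analytic functions. Omitting the trivial representation is harmless, as $H$ has no nonzero invariant distribution.

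Let $H_V\subset H^i_!(X,V)$ be spanned by the images of $H^i_c(X,\Lambda)$ under all maps $\Lambda\to V$. It is a semisimple Hecke module whose eigensystems are cuspidal. Since $D(H)$ is flat over $\Lambda$ \cite[\S4]{ST}, we get Hecke-equivariant injections
\[
M\hookrightarrow D(H)\otimes_\Lambda M\hookrightarrow\prod_V\Hom(H_V,V).
\]
As $M$ is compact, $\TT$ acts on it. A power of the Jacobson radical of $\TT$ maps $M$ into $\fm_\Lambda M$. So its elements have spectral radius less than $1$ on each of the Banach completions of $D(H)\otimes M$, and analytic functions such as $c_\tau$ act there. On the factor indexed by $V$, both $\Delta_\tau$ and $c_\tau$ act by $(k_\tau-1)^2$.

In the quaternionic case the action is faithful, since every $\pi\in\cA_Q$ contributes to $\Pi_Q$. We transfer this to the Hilbert case by counting. Fix $V$ and put $V_n=V\otimes L[H/H^{p^n}]$. We claim that in both cases, for $t\in\TT$,
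\begin{equation}\label{eq:count}
\dim tH^i_!(X,V_n)=\rk_\Lambda(tM)\cdot\dim V_n+o(\dim V_n).
\end{equation}
The groups $H^*_c(X,-)$ and $H^*(X,-)$ are computed by bounded complexes of finite free $\Lambda$-modules. The operation of forgetting supports and applying a Hecke operator comes from a map of these complexes. Such maps form a compact set, so the same is true for $t$. The rank of the induced map on cohomology is a linear combination of ranks of matrices built from this map and the differentials. By Harris's theorem \cite{Har}, a matrix of rank $r$ over $\Lambda$ has rank $r\dim V_n+o(\dim V_n)$ on $V_n$. This proves \eqref{eq:count}.

By the Jacquet--Langlands correspondence, the left sides of \eqref{eq:count} for $B_\varnothing$ and for the Hilbert modular variety differ by a fixed nonzero factor. If $t\neq0$, then $tM$ has positive rank for $B_\varnothing$. Hence it has positive rank in the Hilbert case too.
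\end{proof}

\subsection{Finiteness over a ramified torus}
We now choose $H$. For $\fp\mid p$, let $K_\fp=F_\fp(\gamma)$ with $\gamma^2=\varpi_\fp$, and let $e$ be the absolute ramification index of $K_\fp$. Write $M_2(F_\fp)=K_\fp\oplus K_\fp\iota$, where conjugation by $\iota$ is the nontrivial automorphism of $K_\fp/F_\fp$. Then $\mathfrak{sl}_2(F_\fp)=F_\fp\gamma\oplus K_\fp\iota$. For integers $m\gg m'\gg0$, put
\[
\mathfrak h=p^m\bigoplus_\fp\bigl(p^{-m'}\cO_{F_\fp}\gamma\oplus\cO_{K_\fp}\iota\bigr),\qquad H=\exp\mathfrak h.
\]

We give $\mathfrak h$ a weighted basis. Let $w_0$ be a rational number slightly larger than $1/(p-1)$. On the first summands take any basis, with all weights $w_0$. On the second take the elements $p^m\zeta_a\gamma^j\iota$ for $0\leq j<e$, with weight $w_0+j/e$, where $(\zeta_a)$ is a $\ZZ_p$-basis of the maximal unramified subring of $\cO_{K_\fp}$. All the weights $w_l$ satisfy
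\begin{equation}\label{eq:range}
\frac1{p-1}<w_l<\frac p{p-1}.
\end{equation}
Let $h_l\in H$ be the exponentials of the basis vectors, and put $b_l=h_l-1$. We write $u_1,\dots,u_g$ for the $b_l$ from the first summands; they commute with each other. We write $b_{\fp,a,j}$ for the others. For large $m$, the weights define a $p$-valuation $\omega$ on $H$ with ordered basis $(h_l)$ and with $\omega([h,h'])>\omega(h)+\omega(h')$ for $h,h'\neq1$.

\begin{proposition}\label{prop:finite}
The module $M$ is finitely generated over the commutative ring $\TT[[u_1,\dots,u_g]]$.
\end{proposition}
\begin{proof}
Localize at a maximal ideal $\fm$ of $\TT$, and choose a surjection $\cO[[x_1,\dots,x_n]]\to\TT$. Choose generators $m_1,\dots,m_r$ of $M$ over $\Lambda$. Let $P=\Lambda[[x]]^r$, with basis $e_1,\dots,e_r$, and let $\cK$ be the kernel of $P\to M$.

For a rational $\mu>0$ and an integer $N\geq1$, define a valuation on $P[1/p]$ by
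\[
\nu_N\Bigl(\sum c_{J,I,s}\,x^Jb^Ie_s\Bigr)=\min\bigl(\val_p c_{J,I,s}+\mu|J|+p^{-N}w\cdot I\bigr).
\]
On $\Lambda$ this is the norm of radius $p^{-1/p^N}$ of \cite[\S4]{ST}. Commutators have higher valuation than products, so the associated graded module is free over a commutative ring. It is $k[Y^{\pm1},x,b]^r$, where $Y$ is the symbol of $\varpi$.

\emph{Step 1: the symbols of $\cK$.} For $f\in P$ not divisible by $\varpi$, let $\init(f)\in k[x,b]^r$ be the sum of those terms of $f\bmod\varpi$ for which $(|J|,w\cdot I)$ is lexicographically smallest. The elements $\init(f)$ with $f\in\cK$ span a bigraded submodule $\cJ$. Choose finitely many $f_\alpha\in\cK$ such that the $\init(f_\alpha)$ generate $\cJ$. Fix $\mu$ so small that $\mu$ times the $x$-degree of each $\init(f_\alpha)$ is less than $\val_p\varpi$. For all large $N$, the $\nu_N$-symbol of $f_\alpha$ is then $\init(f_\alpha)$. So every homogeneous element of $\cJ[Y]$ is the symbol of an element of $\cK$.

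We claim that, conversely, the symbol of every $f\in\cK$ lies in $\cJ[Y]$. Choose monomials $x^Jb^Ie_s$ that form a basis of a complement $C$ of $\cJ$, and let $P'\subset P$ be their closed $\cO$-span. Then $P'\cap\cK=0$. Indeed, $M$ is $\cO$-flat, so a nonzero element of the intersection can be divided until it is nonzero modulo $\varpi$, and its initial form would lie in $C\cap\cJ$. By successive approximation for $\nu_N$, we can write $f=f'+f''$ with $f'\in P'$ and $f''\in\cK$, where the part of $f'$ of valuation $\nu_N(f)$ is the $C[Y]$-component of the symbol of $f$. But $f'\in P'\cap\cK$, so that component vanishes.

\emph{Step 2: the symbol of $\Delta_\tau$.} Let $\tau\in\Sigma_\fp$, with extensions $\sigma,\sigma'$ to $K_\fp$. Let $\beta$ run through the basis $(\zeta_a\gamma^j)$ of $K_\fp/\QQ_p$, with dual basis $\beta^*$ for the trace form. Put $Z_\sigma=\sum_\beta\beta\iota\otimes\sigma(\beta^*)$. Then $Z_\sigma$ and $Z_{\sigma'}$ are root vectors in the $\tau$-factor, for the Cartan subalgebra spanned by the $\tau$-component $U_\tau$ of $\gamma$. Hence
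\[
\Delta_\tau=\lambda Z_\sigma Z_{\sigma'}+(\text{a quadratic polynomial in }U_\tau),\qquad\lambda\neq0,
\]
with coefficients that do not depend on $m,m'$ or $N$.

By \eqref{eq:range}, the element $p^N\log(1+b_l)$ has valuation $w_l$ and symbol $\pm b_l^{p^N}$. The element $\gamma$ satisfies an Eisenstein polynomial over the unramified subring. So Euler's formula for the dual basis gives $(\zeta_a\gamma^j)^*=\vartheta\,\zeta_a^*\gamma^{-j}v_j$, where $\vartheta$ is independent of $(a,j)$ and $v_j$ is a principal unit. Thus all terms of $Z_\sigma$ have the same valuation, namely a constant minus $m+N$. Up to a unit of $k[Y^{\pm1}]$, the symbol of $Z_\sigma$ is
\[
\sum_{j=0}^{e-1}\bigl(\lambda_\sigma Y^{d}\bigr)^{-j}\,\ell_{\tau,j},\qquad \ell_{\tau,j}=\sum_a\overline{\tau(\zeta_a^*)}\;b_{\fp,a,j}^{p^N},
\]
where $\lambda_\sigma Y^d$, with $d>0$, is the symbol of $\sigma(\gamma)$. The polynomials $\ell_{\tau,j}$ are the same for $\sigma$ and $\sigma'$, because $K_\fp/F_\fp$ is ramified. On the other hand, $\nu_N(U_\tau)$ is a constant plus $m'-m-N$. For $m'$ and $N$ large, the symbol of $\Delta_\tau$ is therefore that of $\lambda Z_\sigma Z_{\sigma'}$. Moreover $\nu_N(\Delta_\tau)\to-\infty$ as $N\to\infty$.

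\emph{Step 3: conclusion.} Lift $c_\tau$ to a power series in $x$ that converges on the open unit polydisc. As $\mu$ is fixed, the valuations of its truncations are bounded below independently of $N$. By Lemma~\ref{lem:casimir}, $(\Delta_\tau-c_\tau)m_s=0$ in the completion of $M[1/p]$ of radius $p^{-1/p^N}$. So truncations of $(\Delta_\tau-c_\tau)e_s$ come arbitrarily close to $\cK[1/p]$ for $\nu_N$. For large $N$, it follows that the symbol of $\Delta_\tau e_s$ is the symbol of an element of $\cK[1/p]$. By Step 1, its coefficients as a Laurent polynomial in $Y$ lie in $\cJ\cap k[b]^r$.

Now $k[b]^r/(\cJ\cap k[b]^r)$ is the graded module of $M/\fm M$. At a geometric point of its support, the product of the symbols of $Z_\sigma$ and $Z_{\sigma'}$ vanishes identically in $Y$. Hence one of the two vanishes, and so $\ell_{\tau,j}=0$ for all $j$. Letting $\tau$ vary, we find that every $b_{\fp,a,j}$ vanishes there. The graded module is therefore finite over $k[u]$. So $M/(\fm,u)M$ is finite, and the topological Nakayama lemma applies.
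\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:eigen}}
Let $\mathfrak a$ be a minimal prime of $\TT$, contained in the maximal ideal $\fm$. Since $\TT$ is reduced and acts faithfully, $M'=M[\mathfrak a]$ is nonzero. It has positive rank over $\Lambda$, so the length of $M'/\fm_\Lambda^nM'$ grows like $n^{3g+1}$. There is a constant $C$ with $(\fm,u)^{Cn}M'\subset\fm_\Lambda^nM'$ for all $n$. Hence the finite $(\TT/\mathfrak a)[[u]]$-module $M'$ has dimension at least $3g+1$. In particular $\dim\TT/\mathfrak a\geq2g+1$.

The dihedral points lie in finitely many closed subsets of dimension at most $g+1$. So $\operatorname{Spec}\TT/\mathfrak a$ contains a classical $\pi$ without complex multiplication. For such $\pi$, Newton--Thorne \cite[Theorem B]{NT} prove that $H^1_f(F,\ad\rho_\pi)=0$. The local components of $\pi$ are generic. Hence the local quotients $H^1/H^1_f$ vanish away from $p$, and they have dimension $2d_\fp$ at $\fp\mid p$. So the tangent space at $\pi$ has dimension at most $2g$, and $\dim\TT/\mathfrak a=2g+1$.

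It follows that $M'$ has full support over the domain $(\TT/\mathfrak a)[[u]]$. Thus $M$ has full support over $\TT[[u]]$. If $\mathfrak a_y$ is the prime ideal of a point $y$, Nakayama's lemma at the prime $\mathfrak a_y\TT[[u]]$ gives $(M/\mathfrak a_yM)[1/p]\neq0$. By duality, the $y$-eigenspace is nonzero.\qed

\section{Finite slope of trianguline points}\label{sec:main}

This section proves the following result.

\begin{theorem}\label{thm:main}
Let $z=(y,\delta)\in\cZ_Q$, and assume that the Sen weights of all the $\delta_\fp$ lie in $\ZZ_p$. Then $z$ is a limit of classical points of $\cZ_Q$. In particular $z\in\cE_Q$.
\end{theorem}

Throughout, we fix a point $\kappa\in\cW$ whose Sen weights lie in $\ZZ_p$. We study the points of weight $\kappa$ for all $Q$ at once.

\subsection{Isolated points}

\begin{proposition}\label{prop:isolated}
If $z\in\cZ_Q$ is isolated in the fiber of $\cZ_Q$ over $\kappa$, then $z$ is a limit of classical points.
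\end{proposition}
\begin{proof}
By Lemma~\ref{lem:local} and Theorem~\ref{thm:eigen}, we have $\dim_z\cZ_Q\geq g$. Some neighborhood of $z$ is finite over a ball around $\kappa$, with $z$ as its only point above $\kappa$. By the dimension bound, it surjects onto this ball.

Since $\kappa$ has weights in $\ZZ_p$, it is a limit of locally algebraic characters $\kappa_n$ whose weights all tend to $+\infty$. Choose points $z_n=(y_n,\delta_n)$ above them; then $z_n\to z$. For large $n$, the characters $\eta_\fp$ at $z_n$ are de Rham with positive weights. So $\rho_{y_n}$ is de Rham with regular weights, by \cite[Proposition 2.3.4]{BC} and its extension in \cite[Appendix A]{Di}.

The point $y_n$ is pro-modular of tame level $\fn\prod_{\fq\in Q}\fq$. Theorem~\ref{thm:eigen} at that level provides the eigenvector required by Theorem~\ref{thm:jiang}. Hence $\rho_{y_n}=\rho_{\pi_n}$ for a cuspidal $\pi_n$. By (L1), (L2) and the genericity of the local components, $\pi_n\in\cA_Q$.

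Finally, the slopes of $\delta_n$ are eventually constant while its weights tend to infinity. So the two Frobenius eigenvalues of the Weil--Deligne representation at $\fp\mid p$ have valuations that are far apart. Thus $\pi_{n,\fp}$ is a principal series for large $n$, and $z_n$ is classical.
\end{proof}

\subsection{Change of level}

\begin{proposition}\label{prop:level}
Let $y\in\cX_Q$ with $\rho_y$ absolutely irreducible. Let $\fq\nmid\fn pQ$ be a prime such that the eigenvalues of $\rho_y(\mathrm{Frob}_\fq)$ have ratio $N\fq$, and put $Q'=Q\cup\{\fq\}$. Then
\begin{enumerate}
\item $y\in\cX_{Q'}$, and
\item if $(y,\delta)\in\cE_{Q'}$, then $(y,\delta)\in\cE_Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
We know that $\Pi_Q[y]\neq0$ by Theorem~\ref{thm:eigen}. For (1) it suffices to show that $\Pi_{Q'}[y]\neq0$. For (2) it suffices to embed $\Pi_{Q'}[y]$ in $\Pi_Q[y]^4$ as a representation of $\GL_2(F_p)$, since the Jacquet functor is left exact.

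We first recall the Picard--Lefschetz description of $H^1$, with coefficients in $\cO/\varpi^n$, for a proper curve with a regular semistable model at $\fq$. Let $d\colon C^0\to C^1$ be the cochain complex of the dual graph $\mathscr G$. There is a residue map $\res\colon H^1\to C^1(-1)$, whose image is the space $\ker d^*$ of harmonic cochains. Its kernel is the $H^1$ of the special fiber. The classes in this kernel that vanish on all components form $H^1(\mathscr G)=C^1/dC^0$. A class is fixed by inertia exactly when its residue lies in $dC^0$.

We apply this to towers of Shimura curves. We take the colimit over the level at $p$, then the limit over $n$, and then invert $p$. All the maps commute with $\GL_2(F_p)$ and with the Hecke operators away from $\fq$. Let $\Phi$ be a geometric Frobenius at $\fq$. In both cases below, $\Phi^2$ acts on $\mathscr G$ as a central Hecke operator $S$. We use two observations.

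(a) The operator $\theta=T_\fl^2-(1+N\fl)^2S_\fl$ kills the functions on the set of connected components of a Shimura curve. We can choose $\fl$ with $\theta(y)\neq0$, since otherwise $\ad\rho_y$ would be $1\oplus\eps\oplus\eps^{-1}$. A surjection whose kernel is killed by $\theta$ has a canonical inverse up to $\theta$. So in the limit it becomes an isomorphism on $y$-eigenspaces.

(b) By the congruence relation \cite{Ca} and \cite{BLR}, the $y$-eigenspace $W$ in $\tilde H^1$ of a Shimura curve has the form $\rho'\otimes W_0$. Here $\rho'$ is a twist of $\rho_y$ and is unramified at $\fq$. So $\Phi^2$ has two distinct eigenvalues on $W$, and both eigenspaces are isomorphic to $W_0$. Suppose that $\Phi^2$ is scalar on the kernel of an equivariant map $W\to W'$. Then the map is injective on one of the two eigenspaces, and hence $W$ embeds in $W'\oplus W'$.

\emph{Case 1: $B_Q$ is definite.} Put $W=\Pi_{Q'}[y]$. By the \v Cerednik--Drinfeld theorem \cite{BZ,Raj}, the Shimura curve of $B_{Q'}$ has semistable reduction at $\fq$ with rational components. The vertices of $\mathscr G$ form two copies of the Shimura set of $B_Q$. The edges form the Shimura set with Iwahori level at $\fq$, and $d$ is the difference of the two degeneracy maps.

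As $W$ is unramified at $\fq$, its residues lie in $dC^0$. By (a), $\res$ therefore gives a map $W\to\Pi_Q[y]^2$. Its kernel comes from $H^1(\mathscr G)$, where $\Phi^2=S$. So (b) gives the embedding.

Next, $d^*d$ acts on $\Pi_Q[y]^2$ by a scalar matrix of determinant $(1+N\fq)^2-T_\fq^2S_\fq^{-1}$, and this vanishes at $y$. Since $d$ is injective on $\Pi_Q[y]^2$ by (a), we get a nonzero harmonic $y$-eigenvector. The operator $\Phi^2-S$ kills $H^1(\mathscr G)$, so it factors through a map $\ker d^*\to H^1$. The composite of this map with $\res$ is $(N\fq^2-1)S$, which is injective after inverting $p$. Hence $W\neq0$.

\emph{Case 2: $B_Q$ is indefinite.} Let $X$ be its Shimura curve, which has good reduction $\bar X$ at $\fq$. Let $X_0$ be the curve with Iwahori level at $\fq$, and put $W=\tilde H^1(X_0)[y]$. By \cite{Ca,Ja}, the special fiber of $X_0$ consists of two copies of $\bar X$ crossing at the supersingular points, and these points form the Shimura set of $B_{Q'}$. Up to central Hecke operators, the two degeneracy maps restrict to $(1,\mathrm{Frob})$ on one copy and to $(\mathrm{Frob},1)$ on the other.

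Now $\theta$ kills $C^0$. As $W$ is unramified at $\fq$, its residues therefore vanish. Restriction to the two copies of $\bar X$, together with (a), gives an exact sequence
\[
0\to\Pi_{Q'}[y]\to W\xrightarrow{\ r\ }\Pi_Q[y]^2.
\]
The operator $\Phi^2$ is scalar on the kernel of $r$. So (b) embeds $W$, and with it $\Pi_{Q'}[y]$, in $\Pi_Q[y]^4$.

Let $j\colon\Pi_Q[y]^2\to W$ be given by the degeneracy maps. It is Galois equivariant, and
\[
r\circ j=\begin{pmatrix}1&\lambda\Phi\\\lambda'\Phi&1\end{pmatrix}
\]
for some nonzero scalars $\lambda,\lambda'$. The same description of the degeneracy maps shows that $\lambda\Phi+N\fq\,(\lambda'\Phi)^{-1}$ is a spherical Hecke operator at $\fq$. It is therefore scalar on $\Pi_Q[y]$. So the eigenvalues $\alpha$ and $\alpha N\fq$ of $\Phi$ have product $N\fq/\lambda\lambda'$; that is, $\lambda\lambda'\alpha^2=1$. Thus $\ker(r\circ j)$ is nonzero, and $\Phi^2$ is scalar on it. If $r$ were injective, this kernel would equal $\ker j$. It would then be Galois stable and contain $\rho'$, on which $\Phi^2$ is not scalar. Hence $\Pi_{Q'}[y]\neq0$.
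\end{proof}

\subsection{Selmer groups}
Let $z=(y,\delta)\in\cZ_Q$, and write $\ad=\ad\rho_y$. Call $\fp$ \emph{special} for $z$ if $H^2(\cR(\eta_\fp))\neq0$ or $H^0(\cR(\eta_\fp^{-1}))\neq0$. The characters $\eta_\fp$ with this property form a locally finite set. Define
\[
U_\fp\subset H^1(\cR)=\Hom(F_\fp^\times,L)
\]
to be $0$ if $\fp$ is special, and to be the line of unramified homomorphisms otherwise. In both cases $s_\fp$ maps $U_\fp$ injectively into $H^1(E_\fp)$.

Evaluation on $s_\fp$ gives a surjection $D_{\mathrm{rig}}(\ad)\to E_\fp$ with kernel $\cR(\eta_\fp)$. We define local conditions $\cL_v\subset H^1(F_v,\ad)$ as follows.
\begin{itemize}
\item For $\fp\mid p$, take the classes $c$ with $c\cdot s_\fp\in U_\fp\cdot s_\fp$ in $H^1(E_\fp)$.
\item For $\fl\mid\fn$, take the unramified classes.
\item For $\fq\in Q$, fix a Frobenius lift $\phi_\fq$, and take the classes $c$ with $\tr(c(\phi_\fq)\rho_y(\phi_\fq))=0$.
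\end{itemize}
Let $\Sel_Q(z)\subset H^1(G_Q,\ad)$ be the resulting Selmer group, and let $\Sel_Q^*(z)\subset H^1(G_Q,\ad(1))$ be the dual Selmer group.

\begin{lemma}\label{lem:GW}
We have $\dim\Sel_Q(z)\leq\dim\Sel^*_Q(z)$.
\end{lemma}
\begin{proof}
By the long exact sequence and the Euler characteristic formula, the kernel of $H^1(F_\fp,\ad)\to H^1(E_\fp)$ has dimension
\[
d_\fp+h^2(\cR(\eta_\fp))+h^0(F_\fp,\ad)-1.
\]
As $h^2(\cR(\eta_\fp))+\dim U_\fp\leq1$, we get $\dim\cL_\fp\leq d_\fp+h^0(F_\fp,\ad)$.

At the other finite places, $\dim\cL_v=h^0(F_v,\ad)$. For $\fq\in Q$ this follows from (L2). If the local representation is non-split, then $h^0=h^1=0$. If it is split, then $h^0=1$ and $h^1=2$, and the unramified line is not in $\cL_\fq$.

Each of the $g$ real places has $h^0=1$, and neither $\ad$ nor $\ad(1)$ has global invariants. (An invariant in $\ad(1)$ would give $\rho_y\cong\rho_y(1)$, which determinants forbid.) The Greenberg--Wiles formula now gives $\dim\Sel_Q(z)-\dim\Sel_Q^*(z)\leq\sum_\fp d_\fp-g=0$.
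\end{proof}

\begin{definition}
The \emph{complexity} of $z\in\cZ_Q$ is the pair
\[
\cx_Q(z)=\Bigl(\#\{\fp\text{ special for }z\}+\sum_{\fl\mid\fn}h^0(I_\fl,\ad),\ \ \dim\Sel_Q(z)\Bigr),
\]
where $I_\fl$ is the inertia group. We order such pairs lexicographically. The first entry does not depend on $Q$.

A \emph{vertical disc} of level $Q$ is a non-constant morphism $a\mapsto z_a$, of constant weight $\kappa$, from $\DD=\operatorname{Sp}L\langle T\rangle$ to one of the spaces $\cZ\subset\cZ_Q$ of Lemma~\ref{lem:local}.
\end{definition}

Suppose that $z$ is not isolated in the fiber over $\kappa$. Then there is a vertical disc with $z_0=z$: take a curve through $z$ in the fiber, and then a small disc in its normalization.

Put $A=L\langle T\rangle$. A vertical disc carries a family $\rho_A\colon G_Q\to\GL_2(A)$, with fibers $\rho_a$. The trace of this family is not constant, because a given representation admits only countably many $\delta$.

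\begin{lemma}\label{lem:disc}
Let $(z_a)$ be a vertical disc of level $Q$.
\begin{enumerate}
\item The complexity $\cx_Q(z_a)$ takes one value for almost all $a$, and this value is at most $\cx_Q(z_0)$.
\item The cocycle $\xi(\sigma)=\frac{d\rho_A(\sigma)}{dT}\rho_A(\sigma)^{-1}$ specializes to a nonzero class in $\Sel_Q(z_a)$ for almost all $a$.
\item There is a continuous cocycle $\xi^*\colon G_Q\to\ad\rho_A(1)$ that specializes to a nonzero class in $\Sel_Q^*(z_a)$ for almost all $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
A prime $\fp$ is special at only finitely many points of $\DD$, unless $\delta_\fp$ is constant. All the cohomology groups involved are finite modules over the principal ideal domain $A$. Their formation commutes with specialization at almost all $a$, and so does that of kernels, images and annihilators under the Tate pairing. Hence the groups $\Sel_Q(z_a)$ and $\Sel^*_Q(z_a)$ are, for almost all $a$, the fibers of submodules of $H^1(G_Q,\ad\rho_A)$ and $H^1(G_Q,\ad\rho_A(1))$.

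(1) Each contribution to the first entry is upper semicontinuous. So we may assume that each takes its generic value at $0$. The generic Selmer group is then the kernel of a map
\[
H^1(G_Q,\ad\rho_A)\longrightarrow\bigoplus_{\fp\mid p}\frac{H^1(E_{\fp,A})}{A\,U_\fp s_\fp}\oplus\bigoplus_{\fl\mid\fn}H^1(I_\fl,\ad\rho_A)\oplus A^{Q}.
\]
Each $H^1$ here has no $T$-torsion, since the corresponding $h^0$ does not jump at $0$. The quotients have no $T$-torsion either, since $U_\fp$ injects into the fiber at $0$. After localizing at $(T)$, the kernel is therefore a direct summand of a free module. Its reduction modulo $T$ injects into $\Sel_Q(z_0)$.

(2) We have $\tr(\xi(\sigma)\rho_A(\sigma))=\frac d{dT}\tr\rho_A(\sigma)$. So the class of $\xi$ is nonzero at almost all points, and by (L2) it satisfies the conditions at $Q$.

At $\fl\mid\fn$, Grothendieck's monodromy theorem describes $\rho_A|_{I_\fl}$ by a representation of finite image and a nilpotent operator. Away from finitely many points, the conjugacy class of this pair is constant, also to first order. So $\xi$ is unramified there.

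At $\fp\mid p$, differentiating the invariance of $s_\fp$ gives $\xi\cdot s_\fp=\bigl(\frac d{dT}\log\delta_\fp\bigr)\cdot s_\fp$ in cohomology. This logarithmic derivative is unramified, because the weight is constant. It is zero if $\fp$ is special at almost all points.

(3) This follows from (2), Lemma~\ref{lem:GW} and the first paragraph.
\end{proof}

\subsection{Auxiliary primes}

\begin{proposition}\label{prop:aux}
Let $(z_a)$ be a vertical disc of level $Q$, and let $\Omega\subset\DD$ be finite. There are a point $a\in\DD(L)\setminus\Omega$ and a prime $\fq\nmid\fn pQ$ such that the eigenvalues of $\rho_a(\mathrm{Frob}_\fq)$ have ratio $N\fq$ and
\[
\dim\Sel_{Q\cup\{\fq\}}(z_a)<\dim\Sel_Q(z_a).
\]
\end{proposition}

The left side makes sense, because $z_a\in\cZ_{Q\cup\{\fq\}}$ by Proposition~\ref{prop:level}(1).

\begin{proof}
Enlarge $\Omega$ to contain the exceptional points of Lemma~\ref{lem:disc}.

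\emph{Step 1: a point with open image.} The Sen weights of $\rho_a$ are constant. By class field theory, only countably many irreducible two-dimensional representations of $G_Q$ with given Sen weights are abelian on an open subgroup. So for all but countably many $a$, the projective image of $\rho_a$ is Zariski dense in $\PGL_2$.

For some $\sigma$, the function $\tr\ad\rho_A(\sigma)$ is not constant. Its value generates $L$ over $\QQ_p$ for all $a\in\DD(L)$ outside a set of Haar measure zero. Choose $a_0\in\DD(L)\setminus\Omega$ with both properties.

By \cite{Pi}, a compact Zariski dense subgroup of $\PGL_2(L)$ is open in the group of points of a form of $\PGL_2$ over a closed subfield. That subfield contains the adjoint traces, so here it is $L$. As $\mathfrak{sl}_2(L)$ is a perfect Lie algebra, the image of $(\ad\rho_{a_0},\eps)$ is open in $\PGL_2(L)\times\ZZ_p^\times$. Let $\mathcal N\subset G_Q$ be the kernel of this map.

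\emph{Step 2: an element of $G_Q$.} Choose $\sigma_0$ such that $\eps(\sigma_0)\neq\pm1$ and the eigenvalues of $\rho_{a_0}(\sigma_0)$ have ratio $\eps(\sigma_0)$. Let $V$ be either $\ad\rho_{a_0}$ or $\ad\rho_{a_0}(1)$. Then $V$ is irreducible, and $V/(\sigma_0-1)V$ is a line. Moreover $H^1(G_Q/\mathcal N,V)=0$, by Lazard's comparison with Lie algebra cohomology and Whitehead's lemma.

Hence $\xi_{a_0}$ and $\xi^*_{a_0}$ restrict to nonzero equivariant homomorphisms on $\mathcal N$, and their images span the respective $V$. Projecting to $V/(\sigma_0-1)V$, we get two nonzero homomorphisms $\mathcal N\to L$. A group is not the union of two cosets of subgroups of infinite index. So there is $\sigma\in\mathcal N\sigma_0$ such that, for $a=a_0$,
\begin{equation}\label{eq:nonzero}
\xi_a(\sigma)\notin(\sigma-1)\ad\rho_a,\qquad\xi^*_a(\sigma)\notin(\sigma-1)\ad\rho_a(1).
\end{equation}

\emph{Step 3: a Frobenius element.} Consider the function
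\[
f_\sigma=\frac{\tr\rho_A(\sigma)^2}{\psi(\sigma)}-\frac{(1+\eps(\sigma))^2}{\eps(\sigma)}\in A.
\]
It vanishes at $a$ exactly when the eigenvalues of $\rho_a(\sigma)$ have ratio $\eps(\sigma)$. Its derivative at $a_0$ is a nonzero multiple of $\tr(\xi_{a_0}(\sigma)\rho_{a_0}(\sigma))$, which is nonzero by \eqref{eq:nonzero}. So $a_0$ is a simple zero.

By the Chebotarev theorem, $\sigma$ is a limit of arithmetic Frobenius elements $\sigma_n$ at primes $\fq_n\nmid\fn pQ$. Then $f_{\sigma_n}\to f_\sigma$ in $A$. By Hensel's lemma, for large $n$ the function $f_{\sigma_n}$ has a zero $a_n\in\DD(L)$, and $a_n\to a_0$. At each pair $(\sigma_n,a_n)$, the operator $\sigma_n-1$ has rank $2$ on both representations. Condition \eqref{eq:nonzero} says that two augmented matrices have rank $3$, so it holds at $(\sigma_n,a_n)$ for large $n$. Take $(\fq,a)=(\fq_n,a_n)$ for such an $n$, with $a\notin\Omega$.

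\emph{Step 4: the Selmer group shrinks.} Let $c\in\Sel_{Q\cup\{\fq\}}(z_a)$. The local Tate pairings of $c$ with $\xi_a^*$ add up to zero, and they vanish away from $\fq$. So the pairing at $\fq$ vanishes too. By \eqref{eq:nonzero}, $\xi_a^*$ spans the line $H^1_{\mathrm{ur}}(F_\fq,\ad(1))$, whose annihilator is $H^1_{\mathrm{ur}}(F_\fq,\ad)$. Hence $c$ is unramified at $\fq$, and
\[
\Sel_{Q\cup\{\fq\}}(z_a)\subset\Sel_Q(z_a).
\]
The class $\xi_a$ lies in the right side. By \eqref{eq:nonzero} it violates the condition $\cL_\fq$, so the inclusion is strict.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:isolated}, it is enough to show that there is no vertical disc of any level. Suppose that there is one. Among all levels $Q$ and all vertical discs $(z_a)$ of level $Q$, choose one whose generic complexity $\mathbf c$ is minimal.

The slopes are bounded on $\DD$, and $a\mapsto z_a$ has finite fibers. So by (E2), only finitely many $a$ satisfy $z_a\in\cE_Q$. Let $\Omega$ consist of these points and of the points where $\cx_Q(z_a)\neq\mathbf c$. Proposition~\ref{prop:aux} gives $a\notin\Omega$ and a prime $\fq$ such that, with $Q'=Q\cup\{\fq\}$,
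\[
z_a\in\cZ_{Q'},\qquad\cx_{Q'}(z_a)<\mathbf c.
\]
By Lemma~\ref{lem:disc}(1), a vertical disc of level $Q'$ centered at $z_a$ would have generic complexity less than $\mathbf c$. So there is none, and $z_a$ is isolated in the fiber of $\cZ_{Q'}$ over $\kappa$. Proposition~\ref{prop:isolated} and (E1) give $z_a\in\cE_{Q'}$. Proposition~\ref{prop:level}(2) then gives $z_a\in\cE_Q$. This contradicts $a\notin\Omega$.\qed

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $\psi=\det\rho$ and $Q=\varnothing$. Lemma~\ref{lem:choose} gives a point $z=(y,\delta)\in\cZ_\varnothing$ with $\rho_y\cong\rho$. The Sen weights of $\delta$ are among those of $\rho$, so by Theorem~\ref{thm:main} the point $z$ is a limit of classical points $z_n$. For large $n$, these have the same slopes as $z$. If every $\rho_\fp$ is reducible, these slopes can be taken to be zero.

The $p$-stabilized forms attached to the $z_n$ give points on the eigenvariety of overconvergent Hilbert cusp forms \cite{AIP} with the fixed central character. Over a small neighborhood of the weight of $z$, the part of this eigenvariety of bounded slope is finite. So a subsequence of these points converges. The limit is an overconvergent eigenform of finite slope, and its Galois representation is $\rho$.
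\end{proof}

\end{document}
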